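\documentclass[a4paper, oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Av}{\mathrm{Av}}
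\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\brk}[1]{\langle#1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Harder's denominator problem for $\SL_n(\Z)$]{Harder's denominator problem for $\SL_n(\Z)$\\ and critical values of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elliptic cusp form $f$ of level one and weight $w$ gives rise to Eisenstein classes of degree $n-1$ in the cohomology of $\SL_n(\Z)$ for every $3\le n\le w$. We prove that, at every non-Eisenstein prime $p>w$, the denominator of each of these classes is exactly a critical value of the $L$-function of $f$ divided by a canonical period. As applications, we construct torsion in the cohomology of $\SL_3(\Z)$ from critical values, and we prove that the theta lift from the homology of $\SL_n(\Z)$ to cusp forms is integrally surjective at these primes.
\end{abstract}

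\maketitle
\tableofcontents

\section{Introduction}

\subsection{The denominator of Eisenstein classes for $\SL_n(\Z)$}
Let $n\ge3$ and $a,b\ge0$ be integers, and put $\Gamma_n:=\SL_n(\Z)$ and $w:=a+b+n$. Let $f=\sum c_m(f)q^m$ be a normalized cuspidal eigenform of level one and weight $w$. Fix a prime $p$ and an isomorphism $\overline{\Q}_p\cong\C$. Let $K$ be a finite extension of $\Q_p$ containing the $c_m(f)$, with ring of integers $\cO$ and maximal ideal $\fp$. We assume throughout that
\begin{equation}\label{eq:hyp}
p>w\ \text{ and the residual Galois representation $\bar\rho_f$ is absolutely irreducible.}
\end{equation}
This excludes finitely many $p$. We write $x\sim y$ if $x\in\cO^\times y$.

Let $\cM=\cM_{a,b}$ be the module of polynomials over $\cO$ in $v=(v_1,\dots,v_n)$ and $u=(u_1,\dots,u_n)$ which have bidegree $(a,b)$ and are killed by $\sum_i\partial_{v_i}\partial_{u_i}$. Here $v$ lies in the standard representation of $\GL_n$ and $u$ in its dual. For $n=3$, every irreducible algebraic representation of $\SL_3$ arises in this way. Let $\cM^\vee$ be the dual lattice, and let $H^{n-1}_{\rm int}$ be the image of $H^{n-1}(\Gamma_n,\cM^\vee)$ in $H^{n-1}(\Gamma_n,\cM^\vee\otimes K)$.

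The form $f$ determines primitive eigenclasses $\delta^\pm\in H^1(\Gamma_2,\Sym^{w-2}\cO^2)$, periods $\Omega^\pm$, and algebraic critical values
\[
\Lalg(f,r):=\frac{(r-1)!\,L(f,r)}{(2\pi i)^r\,\Omega^{(-1)^{r-1}}}\in\cO\qquad(1\le r\le w-1);
\]
see \S\ref{sec:periods of f}. The group $\GL_n$ has $n-1$ standard parabolic subgroups with Levi factor $\GL_2\times\GL_1^{n-2}$. Restriction to the corresponding faces of the Borel--Serre boundary gives maps (\S\ref{sec:ct})
\[
\res_r\colon H^{n-1}(\Gamma_n,\cM^\vee)\longrightarrow H^1(\Gamma_2,\Sym^{w-2}\cO^2)\qquad(b+1\le r\le b+n-1).
\]
Suppose that $L(f,r)\ne0$, which is automatic unless $r=w/2$. We shall see that there is a unique Hecke eigenclass
\[
\Eis_{f,r}\in H^{n-1}(\Gamma_n,\cM^\vee\otimes K)\quad\text{with}\quad\res_r(\Eis_{f,r})=\delta^{(-1)^r}.
\]
This is the Eisenstein class attached to $f$. Its denominator is the ideal
\[
\Delta(\Eis_{f,r}):=\{x\in\cO\mid x\,\Eis_{f,r}\in H^{n-1}_{\rm int}\}.
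\]

Harder has conjectured that the denominators of Eisenstein classes are governed by special values of $L$-functions \cite{Har21}. For $\SL_2(\Z)$ he proved that the class of weight $k$ has as its denominator the numerator of $\zeta(1-k)$, and a complete proof was given by Bekki and Sakamoto \cite{BS24}. Our main result is the following counterpart in higher rank.

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp}. For all $n\ge3$, $a,b\ge0$, and $b+1\le r\le b+n-1$ with $L(f,r)\ne0$, we have
\[
\Delta(\Eis_{f,r})=\Lalg(f,r)\,\cO.
\]
\end{thm}

\begin{rmk}
Denominators for $\GL_2$ over number fields involve $L$-functions of Hecke characters. See Maennel \cite{Mae93} for totally real fields, and Berger \cite{Ber08} and Branchereau \cite{Bra23} for lower and upper bounds over imaginary quadratic fields. For $\mathrm{Sp}_4(\Z)$, the expected divisibility of a denominator by $\Lalg(f,r)$ motivates Harder's conjecture on congruences, which is studied in \cite{ACIKY, KT26}. For $\GL_n$, Harder \cite{Har10} and Harder and Raghuram \cite{HR20} showed that different constant terms of an Eisenstein class are related by ratios of critical values. Such a ratio gives no upper bound for the denominator, and it does not detect common factors of the two values. We know of no earlier determination of a denominator in terms of the $L$-function of a cusp form. The primes excluded by \eqref{eq:hyp} are not treated here.
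\end{rmk}

\subsection{Reformulation in terms of a theta lift}
The subgroups of $\SL_n$ conjugate to $\GL_{n-1}$ give rise to integral classes $Z_m\in H^{n-1}(\Gamma_n,\cM^\vee)$ for $m\ge1$. For each $z\in H_{n-1}(\Gamma_n,\cM)$, the numbers $\brk{Z_m,z}$ are the non-constant Fourier coefficients of a modular form $\theta(z)$ of level one and weight $w$. Let $t=\sum t_mT_m$, with $t_m\in\cO$, be a primitive Hecke operator which kills every normalized eigenform other than $f$, and put
\[
\Theta_f:=\sum_m t_mZ_m\in H^{n-1}_{\rm int}.
\]
Theorem \ref{thm:main} is an immediate consequence of the following.

\begin{thm}\label{thm:theta}\
\begin{enumerate}
\item The class $\Theta_f$ is a Hecke eigenclass, it spans its eigenspace, and
\[
\res_r(\Theta_f)\sim\Lalg(f,r)\,\delta^{(-1)^r}\qquad(b+1\le r\le b+n-1).
\]
\item The class $\Theta_f$ does not belong to $\fp H^{n-1}_{\rm int}$.
\end{enumerate}
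\end{thm}

\begin{rmk}
Claim (2) is the main difficulty. It is false for $n=2$, where $\Theta_f$ is $\Lalg(f,b+1)$ times a primitive class. For $n=3$, it says that $\Theta_f$ survives modulo $\fp$ even when its restriction to the whole boundary does not.
\end{rmk}

\begin{rmk}
For trivial coefficients, the lift $\theta$ is due to Bergeron, Charollois, and Garc\'ia \cite{BCG20, BCG23} and, in the form used here, to Branchereau \cite{Bra24, Bra25}. We introduce coefficients by the method of Funke and Millson \cite{FM06}. The relation between modular symbols and products of Eisenstein series is studied in \cite{BG01, BCG23}. Testing a class on $\GL_3$ against Eisenstein series on $\GL_2$ is an idea of Mahnkopf \cite{Mah00}. Deducing non-vanishing modulo $p$ from generators of a congruence subgroup goes back to Ash and Stevens \cite{AS86}.
\end{rmk}

\subsection{Strategy of the proof of Theorem \ref{thm:theta}}
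The proof has four steps.
\begin{enumerate}
\item[(I)] In \S\ref{sec:construction}, we show that a constant term of $Z_m$ for $\Gamma_n$ is the class $Z_m$ for $\Gamma_{n-1}$. This gives claim (1) and reduces claim (2) to $n=3$.
\item[(II)] In \S\ref{sec:cycles}, we use a Hecke operator to close up the diagonal flat of $\SL_3$ to an integral cycle, as Harder does with modular symbols (cf.\ \cite[\S3]{BS24}). This shows that the $f$-components of certain triple products of Eisenstein series are integral periods of $\Theta_f$.
\item[(III)] In \S\ref{sec:nonvanishing}, we find Dirichlet characters $\psi$ for which a Dirichlet $L$-value and the twisted value $L(f,\psi,1)$ are both non-zero modulo $\fp$.
\item[(IV)] In \S\ref{sec:proof}, the Dirichlet $L$-values allow us to replace two of the three factors by one Eisenstein series modulo $\fp$. The Rankin--Selberg method then expresses the period in terms of the twisted values of $L(f,s)$, and it is a unit.
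\end{enumerate}

\subsection{Applications to torsion classes and to the theta lift}
Let $n=3$, and let $Y$ be the locally symmetric space of $\Gamma_3$. Since $a+b$ is odd, $\cM$ is not self-dual, and there is no inner cohomology in characteristic zero. The congruences which one expects from denominators therefore have to involve torsion classes.

\begin{thm}\label{thm:torsion}
Let $n=3$, and let $\mathfrak d$ be the ideal generated by $\Lalg(f,b+1)$ and $\Lalg(f,b+2)$. Then $H^3_c(Y,\cM^\vee)$ contains a submodule isomorphic to $\cO/\mathfrak d$ on which the Hecke operator $T(\ell)$ acts by $c_\ell(f)+\ell^{b+1}$ for all primes $\ell\neq p$. If $\mathfrak d\ne\cO$, then $H^3(\SL_3(\Z),\cM)$ has non-zero torsion.
\end{thm}

\begin{rmk}
If $w\equiv2\pmod4$ and $b=w/2-1$, then $L(f,b+1)=0$, so that $\mathfrak d$ is generated by $\Lalg(f,w/2+1)$. This is the value which governs congruences of the Saito--Kurokawa lift of $f$. Brown \cite{Bro07} gives an example of a large prime divisor, with $w=54$ and $p=516223$.
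\end{rmk}

Let $\fm$ be the maximal ideal of the elliptic Hecke algebra attached to $f$ modulo $\fp$.

\begin{thm}\label{thm:surj}
For all $n\ge3$ and $a,b\geq 0$, the $\fm$-component of the theta lift is a surjection
\[
H_{n-1}(\SL_n(\Z),\cM_{a,b})\longrightarrow S_w(\SL_2(\Z),\cO)_\fm.
\]
\end{thm}

\section{Preliminaries and the Eisenstein class}

\subsection{Coefficient modules and Hecke operators}
Let $V:=\Q^n$, with basis $e_1,\dots,e_n$, and write $x=(v,u)$ for an element of $V\oplus V^\vee$. For a $p$-integral $x$, evaluation at $x$ is an element $\ev_x\in\cM^\vee$. We use this notation also for $n=2$. In that case the determinant identifies $V^\vee$ with $V$, and $\ev_{(v,u)}\mapsto v^au^b$ identifies $\cM_{a,b}^\vee$ with $\Sym^{w-2}\cO^2$.

We normalize the Hecke operators by using the $\GL_n$-module $\cM^\vee\otimes\det^b$. Thus, for a prime $\ell$,
\[
T(\ell)=\ell^b\sum_g g,
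\]
where $\det g=\ell$ and $g\Z^n$ runs through the sublattices of index $\ell$ in $\Z^n$. On homology we use the adjoint operator. For $n=2$, this is the usual $T_\ell$.

\subsection{Periods of $f$}\label{sec:periods of f}
For $x,y\in\mathbb P^1(\Q)$ and $P\in\cO[\tau]$ of degree at most $w-2$, put
\[
\Phi^\pm(\{x,y\}\otimes P):=\int_x^yf(\tau)P(\tau)\,d\tau\pm\int_{-x}^{-y}f(\tau)P(-\tau)\,d\tau.
\]
We choose $\Omega^\pm$ so that the values of $\Phi^\pm/\Omega^\pm$ generate $\cO$, and we let $\delta^\pm$ be the cohomology class of this modular symbol.

Let $\T$ be the Hecke algebra over $\cO$ of $M_w(\SL_2(\Z))$. By \eqref{eq:hyp}, the module $H^1(\Gamma_2,\Sym^{w-2}\cO^2)_\fm$ agrees with its compactly supported version, and the cup product is a perfect pairing between its two sign components $H^\pm$. By Faltings and Jordan \cite[Theorem 2.1]{FJ95}, $H^+$ and $H^-$ are free of rank one over $\T_\fm$. In particular, $\T_\fm$ is Gorenstein.

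The elements of $\T$ which kill all normalized eigenforms other than $f$ form a free $\cO$-module of rank one. Let $t=\sum t_mT_m$ be a generator, and define $\eta\in\cO$ by $tf=\eta f$. We normalize the Petersson product to be independent of the level, with $(f,f)=\int_{\Gamma_2\backslash\mathbb H}|f|^2y^{w-2}\,dx\,dy$.

\begin{lem}[Hida \cite{Hid81}]\label{lem:hida}
We have $\brk{\delta^+,\delta^-}\sim\eta$ and $(f,f)\sim\eta\,\Omega^+\Omega^-$.
\end{lem}
\begin{proof}
We can write $\delta^-=t\gamma$ with $\gamma$ a generator of $H^-$. Since $\delta^+$ is a primitive eigenclass, $\brk{\delta^+,\gamma}$ is a unit, and $\brk{\delta^+,\delta^-}=\eta\brk{\delta^+,\gamma}$. The second claim follows by computing this cup product with differential forms.
\end{proof}

For a modular form $g$ of weight $w$ on some $\Gamma(6^k)$, let $\Av(g)$ be the average of its translates under $\SL_2(\Z/6^k)$, and put
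\[
\lambda(g):=\eta\,\frac{(g,f)}{(f,f)}=\sum_mt_m\,c_m(\Av(g)).
\]
The order of $\SL_2(\Z/6^k)$ is prime to $p$. Hence, by the $q$-expansion principle, $\lambda$ is $p$-integral on forms with $p$-integral $q$-expansion. In particular, it preserves congruences modulo $\fp$.

We shall also use the following result of Katz \cite{Kat77}.

\begin{lem}\label{lem:katz}
Let $g$ be a modular form over $\overline{\mathbb F}_p$ of level prime to $p$ and weight $0<k<p$. If $c_m(g)=0$ for all $m$ prime to $p$, then the $q$-expansion of $g$ is constant.
\end{lem}

\subsection{Constant terms}\label{sec:ct}
Let $N$ be the unipotent radical of the stabilizer of $\Q e_n$. Its Lie algebra $\fn$ has the basis $N_1,\dots,N_{n-1}$, where $N_ie_j=\delta_{ij}e_n$. The Koszul complexes of $N(\Z)$ and of $\fn$ differ by the operators $(\exp N_i-1)/N_i$, which are automorphisms of $\cM$. Hence $H^j(N(\Z),\cM^\vee)=H^j(\fn,\cM^\vee)$.

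Since $w-1<p$, the highest weight of $\cM$ is $p$-small, and Kostant's theorem holds over $\cO$ by Polo and Tilouine \cite{PT02}. Thus each $H^j(\fn,\cM^\vee)$ is a lattice in an irreducible representation of $\GL_{n-1}\times\GL_1$. For $j=0,1,\dots,n-1$, the factor $\GL_1$ acts on it with the weights
\begin{equation}\label{eq:weights}
w-1>b+n-2>b+n-3>\dots>b+1>0,
\end{equation}
up to a common shift.

For a polynomial $P\in\cM_{a+1,b}$ in the first $n-1$ pairs of variables, the chain
\begin{equation}\label{eq:kostant}
\frac1{a+1}\sum_{i<n}N_i\otimes\partial_{v_i}P\in\fn\otimes\cM_{a,b}
\end{equation}
is a cycle, because $P$ is harmonic. The map $\sum N_i\otimes P_i\mapsto\sum v_iP_i|_{v_n=u_n=0}$ kills boundaries and sends \eqref{eq:kostant} to $P$. Therefore \eqref{eq:kostant} gives an isomorphism $\cM_{a+1,b}\cong H_1(\fn,\cM_{a,b})$, and dually $H^1(\fn,\cM_{a,b}^\vee)\cong\cM^\vee_{a+1,b}$.

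The numbers \eqref{eq:weights} are distinct modulo $p-1$. So the action of $\mathrm{diag}(1,\dots,1,c)$, where $c$ is a primitive root modulo $p$, splits the Hochschild--Serre spectral sequence of $\Gamma_{n-1}\ltimes N(\Z)$ over $\cO$. Restricting to this subgroup and projecting to the summand $j=1$, we obtain
\[
\ct\colon H^{n-1}(\Gamma_n,\cM_{a,b}^\vee)\longrightarrow H^{n-2}(\Gamma_{n-1},\cM_{a+1,b}^\vee).
\]
Exchanging $V$ and $V^\vee$ gives a map $\ct^*$ with values in $H^{n-2}(\Gamma_{n-1},\cM^\vee_{a,b+1})$. Both maps leave $w$ unchanged. For $b+1\le r\le b+n-1$, we define
\[
\res_r:=(\ct^*)^{r-b-1}\circ\ct^{\,b+n-1-r}\colon H^{n-1}(\Gamma_n,\cM_{a,b}^\vee)\longrightarrow H^1(\Gamma_2,\cM^\vee_{w-1-r,\,r-1}).
\]

\subsection{Uniqueness of the Eisenstein class}
Constant terms intertwine Hecke operators with their Satake transforms. Hence a Hecke eigenclass whose image under some $\res_r$ is a non-zero multiple of $\delta^\pm$ has, at each prime $\ell$, the Hecke polynomial
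\begin{equation}\label{eq:heckepoly}
(X^2-c_\ell(f)X+\ell^{w-1})\prod_{j=b+1}^{b+n-2}(X-\ell^j).
\end{equation}

\begin{prop}\label{prop:unique}
The eigenspace of $H^{n-1}(\Gamma_n,\cM^\vee\otimes\C)$ with Hecke polynomials \eqref{eq:heckepoly} has dimension at most one.
\end{prop}
\begin{proof}
By Franke \cite[Theorems 14, 18, and 19]{Fra98}, the cohomology is the abutment of a Hecke-equivariant spectral sequence of the following shape. Its initial terms are indexed, up to association, by pairs of a parabolic subgroup $MU$ and a discrete automorphic representation $\Pi$ of $M$ with exponent in the closed positive chamber. The corresponding term is induced from the relative Lie algebra cohomology of $\Pi\otimes H^\bullet(\mathrm{Lie}\,U,\cM^\vee\otimes\C)$.

Suppose that such a term has the Hecke polynomials \eqref{eq:heckepoly}. By the uniqueness of cuspidal support \cite{JS81} and the description of the discrete spectrum \cite{MW89}, the representation $\Pi$ is the product of the representation of $\GL_2$ attached to $f$ and of one-dimensional representations of the other blocks of $M$. The first carries the weights $w-1$ and $0$, and the others divide $\{b+1,\dots,b+n-2\}$ into segments.

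By Kostant's theorem, the degree in $H^\bullet(\mathrm{Lie}\,U,-)$ is the number of inversions of the resulting arrangement of \eqref{eq:weights}. Each of the $n-2$ middle weights forms exactly one inversion with the pair $\{w-1,0\}$. The condition on the exponent puts the segments in increasing order, so two segments create a further inversion. The block $\GL_2$ contributes in degree one.

Hence the total degree is at least $n-1$. Equality holds only when there is a single segment and its block contributes in degree zero. There is one such term up to association. It is one-dimensional, because the component group of $M(\R)\cap\mathrm{SO}(n)$ selects one of the two signs.
\end{proof}

\section{Construction of the class $\Theta_f$}\label{sec:construction}

\subsection{The cycles $Z_m(\varphi)$}
Let $\widetilde X$ be the space of positive definite symmetric maps $S\colon V_\R\to V_\R^\vee$, and put $X:=\widetilde X/\R_{>0}$. We write $S[v]:=\brk{v,Sv}$. If $x=(v,u)$ satisfies $\brk{v,u}>0$, then
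\[
D_x:=\{S\in\widetilde X\mid Sv=u\}
\]
has codimension $n$ and is co-oriented by the map $S\mapsto Sv-u$. It projects isomorphically onto a co-oriented submanifold of $X$ of codimension $n-1$, which we also denote by $D_x$. This image does not change when $v$ and $u$ are multiplied by positive scalars.

For a Schwartz function $\varphi$ on $(V\oplus V^\vee)\otimes\mathbb A_f$ and a rational number $m>0$, put
\[
Z_m(\varphi):=\sum_{x\in V\oplus V^\vee,\ \brk{v,u}=m}\varphi(x)\,D_x\otimes\ev_x.
\]
This is a locally finite cycle in $X$. It defines a class in $H^{n-1}(\Gamma,\cM^\vee\otimes\C)$ for every subgroup $\Gamma\subset\Gamma_n$ which fixes $\varphi$. For a lattice $\Lambda\subset V$, let $[\Lambda]$ be the characteristic function of $\Lambda\times\Lambda^\vee$. We put
\[
Z_m:=Z_m([\Z^n])\in H^{n-1}(\Gamma_n,\cM^\vee).
\]

For a primitive vector $e\in\Z^n$, let $\kappa_e(S)$ be the minimum of the quotient form of $S$ on the non-zero vectors of $\Z^n/\Z e$, divided by $S[e]$. This function on $X$ tends to infinity at the closed Borel--Serre face of the line $\Q e$.

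\begin{lem}\label{lem:avoid}
Suppose that $x=(v,u)$ has coordinates in $d^{-1}\Z$, that $\brk{v,u}=m$, and that $v\notin\Q e$ and $\brk{e,u}\ne0$. Then $\kappa_e\le d^4m^2$ on $D_x$.
\end{lem}
\begin{proof}
On $D_x$ we have $S[v]S^{-1}[u]=m^2$. Moreover, $S[v]\ge d^{-2}\kappa_e(S)S[e]$ and $S^{-1}[u]\ge\brk{e,u}^2/S[e]$.
\end{proof}

The same statement holds for hyperplanes, with $v$ and $u$ exchanged.

\begin{lem}\label{lem:hecke}
Let $\Lambda'$ run through the sublattices of prime index $\ell$ in $\Lambda$. On the set where $\brk{v,u}$ is $\ell$-integral, we have
\[
\sum_{\Lambda'}[\Lambda']=1_{\Lambda\times\ell^{-1}\Lambda^\vee}+(\ell+\dots+\ell^{n-2})\,1_{\Lambda\times\Lambda^\vee}+\ell^{n-1}1_{\ell\Lambda\times\Lambda^\vee},
\]
where the middle term is absent for $n=2$. Consequently, as cycles,
\begin{equation}\label{eq:hecke}
T(\ell)Z_m=Z_{\ell m}+\ell^{w-1}Z_{m/\ell}+(\ell^{b+1}+\dots+\ell^{b+n-2})Z_m.
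\end{equation}
\end{lem}
\begin{proof}
We may assume that $v\in\Lambda$ and $u\in\ell^{-1}\Lambda^\vee$. If $u\notin\Lambda^\vee$, then exactly one $\Lambda'$ satisfies $u\in\Lambda'^\vee$, and it contains $v$. If $u\in\Lambda^\vee$, we count the hyperplanes of $\Lambda/\ell\Lambda$ through $v$. Formula \eqref{eq:hecke} follows from the homogeneity of $\ev_x$.
\end{proof}

\subsection{The theta lift}
We let $\SL_2$ act on Schwartz functions by the Weil representation of the quadratic form $\brk{v,u}$. The Fourier transform in $u$ turns $\varphi$ into a function $\widehat\varphi$ on $V^2\otimes\mathbb A_f$, and in this model $\SL_2$ acts through its linear action on $V^2$. The same holds over $\R$.

\begin{prop}\label{prop:modular}
Let $\Gamma\subset\Gamma_n$ be a subgroup of finite index which fixes $\varphi$, and let $z\in H_{n-1}(\Gamma,\cM\otimes\C)$. There is a unique holomorphic modular form $\theta(z,\varphi)$ of weight $w$ whose $m$-th coefficient is $\brk{Z_m(\varphi),z}$ for every $m>0$. The map $\varphi\mapsto\theta(z,\varphi)$ is $\SL_2(\Z)$-equivariant.
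\end{prop}
\begin{proof}
Let $\Psi(x)$ be the pull-back of the Mathai--Quillen Thom form by the section $S\mapsto Sv-u$. We use the following facts from \cite[\S2]{Bra25}. The form $\Psi(x)$ is a closed $n$-form on $\widetilde X$, and it depends $\GL_n(\R)^+$-equivariantly on $x$. It is a polynomial in $x$ times $\exp(-\pi S^{-1}[Sv-u])$. The Schwartz form $e^{-2\pi\brk{v,u}}\Psi(x)$ has weight $n$.

For $P\in\cM\otimes\C$, put
\[
\Psi_P:=P\Bigl(v-\frac{\partial_u}{4\pi},\,u-\frac{\partial_v}{4\pi}\Bigr)\Psi.
\]
The $2n$ operators substituted into $P$ commute. After conjugation by $e^{-2\pi\brk{v,u}}$, they become the operators of the Heisenberg algebra which raise the weight by one. Hence $e^{-2\pi\brk{v,u}}\Psi_P$ has weight $w$. Represent $z$ by a smooth chain $\sum\sigma_j\otimes P_j$ transverse to all the $D_x$. With $y=\mathrm{Im}\,\tau$, define
\[
\theta(z,\varphi)(\tau):=y^{-(a+b)/2}\sum_j\int_{\sigma_j\times\R_{>0}}\sum_x\varphi(x)\,\Psi_{P_j}(\sqrt y\,x)\,q^{\brk{v,u}}.
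\]

We first check convergence. Up to a power of $s$, replacing $S$ by $sS$ amounts to replacing $(v,u)$ by $(s^{1/2}v,s^{-1/2}u)$. For $s\to\infty$, we apply Poisson summation in $u$. The inner sum becomes a power of $s$ times a sum of values of a Schwartz function at the points $s^{1/2}(v,v')$, where $(v,v')$ runs through a lattice in $V^2$. The term at the origin vanishes, since evaluation at the origin is $\SL_2(\R)$-invariant and $w\ne0$. So the integrand decreases rapidly. The case $s\to0$ is symmetric. It follows that $\theta(z,\varphi)$ is a smooth modular form of weight $w$ and depends equivariantly on $\varphi$.

Next we compute the Fourier coefficients. Since $P$ is harmonic, $\Psi_P(x)-P(x)\Psi(x)$ is a combination, with polynomial coefficients, of derivatives of positive order of $\Psi(x)$ with respect to $x$. These derivatives are exact by the homotopy formula, because $\Psi(x)$ is the pull-back of a fixed closed form by a section which is linear in $x$. If $\brk{v,u}\ne0$, scaling $x$ to infinity shows in the same way that $\Psi(x)$ differs from the current of integration over $D_x$ by the differential of a locally integrable form. Here $D_x$ is empty if $\brk{v,u}<0$.

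All these primitives are equivariant and have the same Gaussian decay as $\Psi(x)$. If $\brk{v,u}=m\ne0$, then $v\ne0$ and $u\ne0$, so the sum of the primitives over such $x$ decreases rapidly at both ends of $\R_{>0}$. Stokes' theorem now gives
\[
\theta(z,\varphi)=c_0(y)+\sum_{m>0}\brk{Z_m(\varphi),z}\,q^m.
\]
The function $y^2\partial\theta/\partial\bar\tau$ is modular of weight $w-2>0$ and depends only on $y$, so it is zero. Thus $\theta(z,\varphi)$ is holomorphic. By equivariance, it is holomorphic at every cusp.
\end{proof}

We put $\theta(z):=\theta(z,[\Z^n])\in M_w(\SL_2(\Z))$. The class $\Theta_f=\sum t_mZ_m$ satisfies
\begin{equation}\label{eq:period}
\brk{\Theta_f,z}=\lambda(\theta(z)).
\end{equation}

\subsection{Computation of the constant terms of $\Theta_f$}

\begin{prop}\label{prop:ct}
For $n\ge3$ we have $\ct(Z_m)=\pm Z_m$ and $\ct^*(Z_m)=\pm Z_m$ modulo torsion, with signs independent of $m$.
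\end{prop}
\begin{proof}
By symmetry it suffices to treat $\ct$, and we may compute over $\C$. Write $v=(\bar v,v_n)$ and $u=(\bar u,u_n)$. We use coordinates $(\bar S,h,\xi)$ on $\widetilde X$, defined by
\[
S[v]=\bar S[\bar v]+h\,(v_n-\xi(\bar v))^2\qquad(\xi\in N(\R)=\mathrm{Hom}(\R^{n-1},\R)).
\]
The set $\{\kappa_{e_n}>m^2\}$ is contractible and stable under $\Gamma_{n-1}\ltimes N(\Z)$. By Lemma \ref{lem:avoid}, the restriction of $Z_m$ to this group is therefore represented by $Z'+Z''$, where $Z'$ consists of the terms with $u_n=0$ and $Z''$ of those with $\bar v=0$.

We may average these currents over the torus $N(\R)/N(\Z)$. If $\bar v=0$, then $D_x\subset X$ is a level set of $\xi$. So the average of $Z''$ has degree $n-1\ge2$ along $N$, and it does not contribute to $\ct$.

If $u_n=0$, then $D_x$ is defined by $\bar S\bar v=\bar u$ and $\xi(\bar v)=v_n$. Since $\bar v\ne0$, averaging replaces the sum over $v_n\in\Z$ by the integral over $v_n\in\R$. Thus the average of $Z'$ is the $N(\R)$-invariant current
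\[
\pm\sum_{\brk{\bar v,\bar u}=m}D_{(\bar v,\bar u)}\wedge d\xi(\bar v)\otimes\xi\cdot\ev_{((\bar v,0),(\bar u,0))}.
\]
The cocycle $\xi\mapsto\xi(\bar v)\,\ev_{((\bar v,0),(\bar u,0))}$ on $\fn$ takes the value $P(\bar v,\bar u)$ on the cycle \eqref{eq:kostant}. Its class is therefore $\ev_{(\bar v,\bar u)}\in\cM_{a+1,b}^\vee$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}(1)]
By Proposition \ref{prop:ct} and \eqref{eq:hecke}, we have $\res_r(\Theta_f)=\pm tZ_1$, where $Z_1$ is now the class for $\Gamma_2$ and $\cM_{w-1-r,r-1}$. The group $\Gamma_2$ acts simply transitively on the integral pairs with $\brk{v,u}=1$. Hence, up to a unit, $Z_1$ is Poincar\'e dual to $\{0,\infty\}\otimes\tau^{r-1}$. For $\epsilon=(-1)^{r-1}$ this gives
\[
\brk{tZ_1,\delta^\epsilon}\sim\eta\,\Lalg(f,r)\quad\text{and}\quad\brk{tZ_1,\delta^{-\epsilon}}=0.
\]
Since $tZ_1$ is a combination of $\delta^+$ and $\delta^-$, Lemma \ref{lem:hida} shows that $tZ_1\sim\Lalg(f,r)\delta^{-\epsilon}$.

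We return to $\Gamma_n$. The orbits of $\GL_n(\widehat\Z)$ on $\{\brk{v,u}=m\}$ are determined by the contents of $v$ and $u$. So the $\C$-span of the $Z_m$ is stable under all Hecke operators. By Proposition \ref{prop:modular}, we can write $Z_m=\sum_gc_m(g)Z^g$, where $g$ runs through the normalized eigenforms in $M_w(\SL_2(\Z))$, and then $\Theta_f=\eta Z^f$. By \eqref{eq:hecke}, the $Z^g$ belong to distinct eigenspaces of the $T(\ell)$. As the Hecke algebra is commutative, $\Theta_f$ is an eigenclass for all of it.

Finally, there is an index $r\ne w/2$, and for it $\res_r(\Theta_f)\ne0$. Thus $\Theta_f$ has the Hecke polynomials \eqref{eq:heckepoly}, and it spans its eigenspace by Proposition \ref{prop:unique}.
\end{proof}

\section{Periods}\label{sec:cycles}

For $n=3$, define the ideal
\[
I:=\brk{\Theta_f,H_2(\Gamma_3,\cM)}\subset\cO.
\]
Our goal is to prove that $I=\cO$. For this purpose we may enlarge $K$, and we do so without comment. In this section we construct elements of $I$.

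\subsection{Descent to level one}

\begin{dfn}
Let $n\in\{2,3\}$. Let $\phi$ be an $\cO$-valued Schwartz function on $(V\oplus V^\vee)\otimes(\Q_2\times\Q_3)$ such that $\phi(v,cu)=\phi(v,u)$ for all $c\in\Z_2^\times\times\Z_3^\times$. Let $\Lambda\subset V$ be a lattice which agrees with $\Z^n$ at $p$. We write $\phi[\Lambda]$ for the function which is $\phi$ at $2$ and $3$, and is $[\Lambda]$ at the other primes. A finite sum of such functions is called \emph{admissible}. It is called \emph{good} if, in addition, each $\phi$ vanishes wherever one of the $2n$ coordinates is zero.
\end{dfn}

In the rest of this section $n=3$. Given $\varphi$, we let $M$ be a sufficiently divisible positive integer prime to $p$, and $\Gamma(M)\subset\Gamma_3$ the principal congruence subgroup.

\begin{lem}\label{lem:descent}
If $\varphi$ is admissible and $z\in H_2(\Gamma(M),\cM)$, then $\lambda(\theta(z,\varphi))\in I$.
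\end{lem}
\begin{proof}
We may assume that $\varphi=\phi[\Lambda]$. The form $\theta(z,\varphi)$ has level a power of $6$. Averaging it corresponds to averaging $\widehat\phi$ over $\SL_2(\Z_2\times\Z_3)$. The function $\widehat\phi$ is $\cO$-valued and invariant under the matrices $\mathrm{diag}(1,c)$, so its average is $\cO$-valued and invariant under $\GL_2(\Z_2\times\Z_3)$.

We regard this average as a function on $A^2$, where $A$ is a finite quotient of a lattice in $V\otimes(\Q_2\times\Q_3)$. Two pairs which generate the same subgroup of $A$ lie in the same orbit of $\GL_2(\Z_2\times\Z_3)$. By M\"obius inversion on the set of subgroups, the average is an $\cO$-linear combination of the characteristic functions of $A'^2$ for subgroups $A'\subset A$. Transforming back, we obtain
\[
\Av(\theta(z,\varphi))=\sum_j x_j\,\theta(z,[\Lambda_j])\qquad(x_j\in\cO),
\]
where the lattices $\Lambda_j$ agree with $\Z^3$ at $p$ and are stable under $\Gamma(M)$.

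Choose $g_j\in\GL_3(\Z_{(p)})$ of positive determinant with $g_j\Lambda_j=\Z^3$. Then $\theta(z,[\Lambda_j])=\theta(z_j)$, where $z_j$ is the image of $g_jz$ in $H_2(\Gamma_3,\cM)$. The lemma follows from \eqref{eq:period}.
\end{proof}

\subsection{Closing up the diagonal flat}
Let $B$ be the union of the closed faces in the Borel--Serre boundary of $X$ which belong to the lines and planes that are $\Gamma(M)$-equivalent to a coordinate line or a coordinate plane.

For a prime $\ell\equiv1\pmod M$ different from $p$, the matrices $g$ in the definition of $T(\ell)$ can be chosen congruent to $1$ modulo $M$. Then $T(\ell)$ acts at level $\Gamma(M)$, and it preserves each face of $\Gamma(M)\backslash B$. Let $\mathcal H$ be the polynomial ring over $\cO$ in these operators, and let $\fM\subset\mathcal H$ be the maximal ideal generated by $\fp$ and the elements $T(\ell)-c_\ell(f)-\ell^{b+1}$.

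\begin{lem}\label{lem:boundary}
We have $H_1(\Gamma(M)\backslash B,\cM)_\fM=0$.
\end{lem}
\begin{proof}
Let $\omega$ be the cyclotomic character modulo $p$, and let $G$ be the absolute Galois group of $\Q(\mu_M)$. The eigenvalues attached to $\fM$ are the Frobenius traces of $\bar\rho_f\oplus\omega^{b+1}$ on $G$. Since $\bar\rho_f$ and $\omega$ are unramified outside $p$, their images do not change on restriction to $G$.

The closed faces are contractible. Two of the same type are disjoint, and two of different types meet at most in the face of a Borel subgroup. By the Mayer--Vietoris and Hochschild--Serre sequences, it suffices to consider the following modules:
\begin{itemize}
\item $H_0$ of a Borel subgroup of $\Gamma(M)$;
\item $H_0(L,H_1(U,\cM))$ and $H_1(L,H_0(U,\cM))$, where $L\ltimes U\subset\Gamma(M)$ is the stabilizer of a coordinate line or plane, so that $L$ is the principal congruence subgroup of level $M$ in $\SL_2(\Z)$.
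\end{itemize}
On the two modules of type $H_0$, every system of eigenvalues modulo $\fp$ is a sum of three powers of $\omega$.

On the last module, $T(\ell)$ is the sum of a twist of the Hecke operator of $L$ and the contribution of the factor $\GL_1$. By \S\ref{sec:ct}, $H_0(U,\cM)$ is the irreducible module of extreme weight. So the contribution of $\GL_1$ is $\ell^{b}\cdot\ell^{2}\cdot\ell^{a}=\ell^{w-1}$ for a line and $\ell^b\cdot\ell^{-b}=1$ for a plane. Thus the eigenvalues are the traces of $\rho\oplus\omega^j$, where $\rho$ is a two-dimensional representation of $G$ and $j\in\{0,w-1\}$.

Now $\bar\rho_f$ is irreducible and $0<b+1<w-1<p-1$. By the theorems of Chebotarev and Brauer--Nesbitt, none of these systems is the one attached to $\fM$.
\end{proof}

For a good function $\varphi$, with $n=2$ or $n=3$, we put
\[
F(\varphi):=\sum_{v_iu_i>0\text{ for all }i}\varphi(v,u)\,\sgn(v_1\cdots v_n)\,v_1^au_2^b\,q^{\brk{v,u}}.
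\]
In both cases $a$ and $b$ are the integers with $a+b+3=w$.

\begin{prop}\label{prop:flat}
Let $n=3$, let $\varphi$ be good, and suppose that $F(\varphi)\in M_w(\Gamma_1(6^k))$ for some $k$. Then $\lambda(F(\varphi))\in I$.
\end{prop}
\begin{proof}
We take $M$ divisible by $6^k$. Let $e$ be a primitive vector congruent to a coordinate vector modulo $M$, and let $x=(v,u)$ lie in the support of $\varphi$. Then $v\notin\Q e$ and $\brk{e,u}\ne0$, since otherwise some coordinate of $x$ would be very close to zero in $\Q_2\times\Q_3$. The same holds with $v$ and $u$ exchanged. By Lemma \ref{lem:avoid}, the closure of $Z_m(\varphi)$ in the Borel--Serre bordification does not meet $B$.

Let $C$ be the closure of the flat of diagonal forms in $X$, with the coefficient $v_1^au_2^b\in\cM$. It is a compact $2$-chain with boundary in $B$ (see \cite{AR79}). If no coordinate of $x$ is zero, then $D_x$ meets the flat if and only if all the $v_iu_i$ are positive. The intersection is then the point $\mathrm{diag}(u_i/v_i)$, with the sign $\sgn(v_1v_2v_3)$. Hence
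\[
\sum_{m>0}(Z_m(\varphi)\cdot C)\,q^m=F(\varphi).
\]

By Lemma \ref{lem:boundary}, there is $\sigma\in\mathcal H\smallsetminus\fM$ such that $\partial(\sigma C)$ bounds an integral chain $C'$ in $\Gamma(M)\backslash B$. Then $z:=\sigma C-C'$ defines a class in $H_2(\Gamma(M),\cM)$, and $\brk{Z_m(\varphi),z}=Z_m(\varphi)\cdot\sigma C$.

For $\ell\equiv1\pmod M$, the components of $\varphi$ away from $\ell$ are fixed by the matrices $g$, and also by multiplication of $v$ or $u$ by $\ell$. So \eqref{eq:hecke} holds for the cycles $Z_m(\varphi)$. It follows that $\theta(z,\varphi)=\sigma'F(\varphi)$, where $\sigma'$ is obtained from $\sigma$ by substituting $T_\ell+\ell^{b+1}$ for $T(\ell)$. Since $\lambda\circ T_\ell=c_\ell(f)\lambda$ and $\sigma\notin\fM$, we have $\lambda(\sigma'F(\varphi))\sim\lambda(F(\varphi))$. Now apply Lemma \ref{lem:descent}.
\end{proof}

\section{Simultaneous non-vanishing modulo $\fp$}\label{sec:nonvanishing}

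\begin{prop}\label{prop:nonvanishing}
Let $1\le k\le w-2$. For every sufficiently large $\nu$, there is a primitive Dirichlet character $\psi$ of conductor $2^\mu3^\nu$, for some $\mu\ge0$, such that $\psi(-1)=(-1)^k$ and
\[
L(\psi,1-k)\quad\text{and}\quad\frac{L(f,\psi,1)}{2\pi i\,\Omega^{\psi(-1)}}
\]
are both $p$-adic units.
\end{prop}

This follows from the two lemmas below.

\begin{lem}
The value $L(\psi,1-k)$ is a $p$-adic unit for all but finitely many $\psi$ with $\psi(-1)=(-1)^k$ whose conductor is of the form $2^\mu3^\nu$.
\end{lem}
\begin{proof}
Friedman \cite{Fri82}, extending a theorem of Washington \cite{Was78}, proved that the $p$-part of the class number is bounded in the cyclotomic $\Z_2\times\Z_3$-extension of any abelian number field. We apply this to the fields $\Q(\mu_{2^\mu3^\nu p})$. Let $\omega$ now denote the Teichm\"uller character. In the analytic formula for the relative class number, all the factors $L(\chi,0)$ with $\chi\ne\omega^{-1}$ are integers of an unramified extension of $\Q_p$. Hence all but finitely many of them are units. The lemma follows from the Kummer congruence $L(\psi,1-k)\equiv L(\psi\omega^{k-1},0)\pmod p$ for $\psi\neq 1$.
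\end{proof}

\begin{lem}
For every sign $\epsilon$ and every $\nu\ge2$, there is a primitive character $\psi$ of conductor $2^\mu3^\nu$, for some $\mu\ge0$, such that $\psi(-1)=\epsilon$ and $L(f,\psi,1)/(2\pi i\,\Omega^\epsilon)$ is a $p$-adic unit.
\end{lem}
\begin{proof}
For a prime $\ell\nmid N$, put
\[
G(N,\ell):=\left\{g\in\SL_2(\Z[1/\ell])\ \middle|\ g\equiv\begin{pmatrix}1&*\\0&1\end{pmatrix}\bmod N\right\}.
\]
By a theorem of Vaserstein \cite{Vas72} (see also \cite{Lie81}), this group is generated by its upper and lower triangular unipotent elements.

Put $h(x,y):=\Phi^\epsilon(\{x,y\}\otimes1)/\Omega^\epsilon\bmod\fp$. This is a modular symbol which is invariant under $\Gamma_1(p)$ and is an eigenvector for $\Gamma_0(p)$. It is non-zero, because the polynomials $(c\tau+d)^{w-2}$ span all polynomials of degree at most $w-2$ modulo $p$. For a primitive character $\chi$ modulo $3^\nu$, the twist
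\[
h_\chi(x,y):=\sum_{c\in(\Z/3^\nu)^\times}\chi^{-1}(c)\,h(x+c/3^\nu,\,y+c/3^\nu)
\]
is invariant under $\Gamma_1(3^{2\nu}p)$ and is an eigenvector for $\Gamma_0(3^{2\nu}p)$.

\emph{Step 1.} Let $(h',N)$ be $(h,p)$ or $(h_\chi,3^{2\nu}p)$. We claim that if $h'(\infty,\gamma\infty)=0$ for all $\gamma\in\Gamma_1(N)$, then $h'=0$. Indeed, $h'$ is then a boundary symbol, so $T_\ell$ acts on it by $1+\ell\equiv2$ for the primes $\ell\equiv1\pmod N$. On the other hand, $T_\ell$ acts by $c_\ell(f)$. If $c_\ell(f)\equiv2$ for all these $\ell$, then the restriction of $\bar\rho_f$ to $\Q(\mu_N)$, which is semisimple, is trivial. Then $\bar\rho_f$ has abelian image, contrary to \eqref{eq:hyp}.

\emph{Step 2.} We claim that $h_\chi\ne0$ for some primitive $\chi$. Otherwise, Fourier inversion on $(\Z/3^\nu)^\times$ shows that $h$ is invariant under translation by $1/3$. The group $G(p,3)$ is dense in $\SL_2(\Q_3)$, and it meets the maximal subgroup $\SL_2(\Z_3)$ in $\Gamma_1(p)$. So $h$ is invariant under all of $G(p,3)$. Then $g\mapsto h(x,gx)$ is a homomorphism on $G(p,3)$ which does not depend on the cusp $x$. It kills the unipotent elements, and so it is zero. This contradicts Step 1.

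\emph{Step 3.} Fix such a $\chi$, and put $N=3^{2\nu}p$. We claim that $h_\chi(\infty,x)\ne0$ for some $x\in\Z[1/2]$. Suppose not. Every $g\in G(N,2)$ is the product of an element of $\Gamma_0(N)$ and an upper triangular element of $\SL_2(\Z[1/2])$, in this order. Hence $h_\chi(g\infty,g0)=0$. Multiplying $g$ on the right by a triangular unipotent matrix preserves one of the two cusps $g\infty$ and $g0$. By Vaserstein's theorem, it follows that $h_\chi(\infty,g\infty)=0$ for all $g\in G(N,2)$. This contradicts Step 1.

\emph{Step 4.} Let $2^j$ be the denominator of this $x$. By Fourier inversion on $(\Z/2^j)^\times$, there is a character $\chi'$ modulo $2^j$ such that
\[
\sum_{c\in(\Z/2^j3^\nu)^\times}(\chi\chi')^{-1}(c)\,h\bigl(\infty,c/2^j3^\nu\bigr)\ne0.
\]
Since $h(-x,-y)=\epsilon h(x,y)$, the character $\chi\chi'$ has sign $\epsilon$. Let $\psi$ be the associated primitive character. By the Hecke relation at $2$, the sum is an $\cO$-multiple of the same sum formed with $\psi$ and its conductor. By Birch's formula, the latter is the reduction of a unit times $L(f,\psi,1)/(2\pi i\,\Omega^\epsilon)$; see \cite[Chapter I]{MTT86}.
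\end{proof}

\section{Proof of Theorem \ref{thm:theta}(2)}\label{sec:proof}

First let $n=3$. Apply Proposition \ref{prop:nonvanishing} with $k=a+1$ and with $k=b+1$, and call the resulting characters $\alpha$ and $\beta^{-1}$. Thus
\begin{equation}\label{eq:units}
L(\alpha,-a),\qquad L(\beta^{-1},-b),\qquad\frac{L(f,\alpha,1)}{2\pi i\,\Omega^{\alpha(-1)}},\qquad\frac{L(f,\beta^{-1},1)}{2\pi i\,\Omega^{\beta(-1)}}
\end{equation}
are units. The character $\alpha\beta$ is odd, since $a+b$ is odd.

We take both conductors divisible by a large power of $3$. Then each of $\alpha(2)$ and $\beta(2)$ is either zero or a root of unity of large order prime to $p$. So we may also assume that the Euler factors at $2$ of $L(f,\alpha,1)$ and $L(f,\beta,w-1)$ are units. Put
\[
E:=\sum_{(m,6)=1}\ \sum_{de=m}\alpha(d)d^{w-2}\beta(e)\,q^m.
\]
This is an Eisenstein series of weight $w-1$ and character $\alpha\beta$, whose level is a power of $6$.

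\subsection{Products of two Eisenstein series}

\begin{prop}\label{prop:double}
There is a good function $\varphi'$ for $n=2$ such that $F(\varphi')\in M_{w-1}(\Gamma_1(6^k))$ for some $k$ and $F(\varphi')\equiv E\pmod\fp$.
\end{prop}
\begin{proof}
Let $A$ be the conductor of $\alpha$. Let $G_1$ and $G_2$ be the Eisenstein series of weights $a+1$ and $b+1$ whose non-constant parts are $\sum_{d,e\ge1}\alpha(d)d^aq^{de}$ and $\sum_{d,e\ge1}d^b\beta(e)q^{de}$. Put
\begin{align*}
E_1&:=G_1(\tau)-G_1(3\tau)=\sum_{d,e\ge1,\ 3\nmid e}\alpha(d)d^aq^{de},\\
E_2&:=G_2(A\tau)-3^bG_2(3A\tau)=\sum_{d,e\ge1,\ 3\nmid d}d^b\beta(e)q^{Ade}.
\end{align*}
Then $E_1E_2=F(\phi[\Z^2])$, where $\phi(v,u)=\frac14\alpha(v_1)\beta(v_2/A)$ if $v_1,v_2/A,u_1,u_2$ are integral and $3\nmid u_1u_2$, and $\phi(v,u)=0$ otherwise. The function $\phi[\Z^2]$ is good.

Let $\mathcal W$ be the module generated by $E_1E_2$ over $\cO$ and the operators $T_\ell$ with $\ell\nmid6p$. We have $\phi(\ell v,u)=\alpha\beta(\ell)\phi(v,u)$, so Lemma \ref{lem:hecke} gives
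\[
T_\ell F(\phi[\Lambda])=\ell^b\sum_{\Lambda'}F(\phi[\Lambda']).
\]
Hence every element of $\mathcal W$ is of the form $F(\varphi')$ with $\varphi'$ good.

Let $\mathcal C$ be the set of cusps $x/y$, with $x$ and $y$ coprime, such that $\mathrm{ord}_3(y)=\mathrm{ord}_3(A)$. We compute the constant terms on $\mathcal C$ from the following standard formulas.
\begin{itemize}
\item If $3\mid y$, the constant term of $G_1$ at $x/y$ is $\frac12\alpha^{-1}(x)L(\alpha,-a)$ when $A\mid y$, and is zero otherwise.
\item If $3\nmid y$, the constant term of $G_2$ at $x/y$ is $\beta(y)L(\beta^{-1},-b)$ times a fixed unit.
\item If $G$ has weight $k$ and $g=(N,y)$, the constant term of $G(N\tau)$ at $x/y$ is $(g/N)^k$ times that of $G$ at $(Nx/g)/(y/g)$.
\end{itemize}
Because of the conditions on $y$, the first two formulas hold in weight one as well. Since $9\mid A$, the form $G_1(3\tau)$ vanishes on $\mathcal C$. At a cusp in $\mathcal C$ with $A\mid y$, the two terms of $E_2$ contribute in the ratio $1:-1/3$. By \eqref{eq:units}, the constant term of $E_1E_2$ on $\mathcal C$ is therefore a unit multiple of the function
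\[
\varkappa(x,y):=\begin{cases}\alpha^{-1}(x)\beta(y/A)&\text{if }A\mid y,\\0&\text{otherwise.}\end{cases}
\]

The correspondences $T_\ell$ with $\ell\nmid6p$ preserve $\mathcal C$, and they act integrally on constant terms. The function $\varkappa$ is a non-zero multiple of the constant term on $\mathcal C$ of the eigenform $\sum_{c,d}\beta(c)\alpha^{-1}(d)(cA\tau+d)^{1-w}$. So $T_\ell$ acts on $\varkappa$ by $\alpha(\ell)\ell^{w-2}+\beta(\ell)=c_\ell(E)$. By the $q$-expansion principle, the image of $\mathcal W$ in $(\cO/\fp)[[q]]$ has a non-zero quotient with these eigenvalues. As this image is finite-dimensional, it contains a non-zero eigenvector $\bar g$ with the same eigenvalues.

Choose $N=2^\mu3^\nu$ such that $\bar g':=\sum_{(m,6)=1}c_{Nm}(\bar g)q^m$ is non-zero. This is again a modular form of weight $w-1$, with the same eigenvalues. It is the reduction of $F(\varphi')$ for a good $\varphi'$, obtained by replacing $\phi(v,u)$ with $N^b\phi(v,Nu)$ and restricting the support to $\brk{v,u}\in\Z_2^\times\times\Z_3^\times$. By Lemma \ref{lem:katz}, $\bar g'$ is the reduction of $c_1(\bar g')E$. In particular $c_1(\bar g')\ne0$, and it remains to multiply $\varphi'$ by a unit.
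\end{proof}

\subsection{The third factor}
Let $N$ be a power of $6$ which is a level of $E$, and let $\varepsilon$ be $\alpha\beta$ regarded as a character modulo $N$. Put $g(v):=\sum_{d\bmod N}\varepsilon(d)e^{2\pi idv/N}$, which is an odd function of $v$, and
\[
E_3:=\sum_{v,u\ge1,\ 3\nmid u}g(v)\,q^{vu}.
\]

\begin{prop}\label{prop:rankin}
The series $E_3$ is a modular form of weight one, and $\lambda(EE_3)$ is a unit.
\end{prop}
\begin{proof}
For $N'\in\{N,3N\}$, let $H_{N'}$ be the value at $s=0$ of
\[
\sum_{(c,d)\ne(0,0)}\frac{\varepsilon(d)\,y^s}{(cN'\tau+d)\,|cN'\tau+d|^{2s}}.
\]
It is a holomorphic modular form of weight one, level $N'$, and character $\varepsilon^{-1}$. Its Fourier expansion shows that $H_N-H_{3N}=-(4\pi i/N)E_3$. Unfolding $H_{N'}$ and using Shimura's Euler product \cite[Lemma 1]{Shi76}, we find that
\[
\int_{\Gamma_0(N')\backslash\mathbb H}\bar fEH_{N'}\,y^{w-2}\,dx\,dy=\frac{2\,(w-2)!}{(4\pi)^{w-1}}\,L^{(6)}(f,\alpha,1)\,L^{(6)}(f,\beta,w-1)=:J,
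\]
where the superscript means that the Euler factors at $2$ and $3$ are removed. The right-hand side is the same for both values of $N'$. Since $\Gamma_0(3N)$ has index $3$ in $\Gamma_0(N)$, the integral for $H_N-H_{3N}$ over $\Gamma_0(3N)\backslash\mathbb H$ is $3J-J=2J$.

The removed Euler factors are units. By Lemma \ref{lem:hida},
\[
\lambda(EE_3)\sim\frac{L(f,\alpha,1)}{2\pi i\,\Omega^{\alpha(-1)}}\cdot\frac{(w-2)!\,L(f,\beta,w-1)}{(2\pi i)^{w-1}\,\Omega^{\beta(-1)}}.
\]
By the functional equation, the second factor is a unit times $L(f,\beta^{-1},1)/(2\pi i\,\Omega^{\beta(-1)})$. Both factors are therefore units by \eqref{eq:units}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}(2)]
Let $n=3$, and take $\varphi'$ as in Proposition \ref{prop:double}. Define $\varphi_3(v_3,u_3):=g(v_3)/2$ for integral $v_3,u_3$ with $3\nmid u_3$, and $\varphi_3:=0$ elsewhere. Since $g(0)=0$, the function $\varphi:=\varphi'\otimes\varphi_3$ is good, and
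\[
F(\varphi)=F(\varphi')E_3\equiv EE_3\pmod\fp.
\]
By Proposition \ref{prop:rankin}, $\lambda(F(\varphi))$ is a unit. By Proposition \ref{prop:flat}, it lies in $I$. Hence $I=\cO$, and $\Theta_f\notin\fp H^2_{\rm int}$.

For $n\ge4$, the map $\ct^{\,n-3}$ preserves integral classes. By Proposition \ref{prop:ct}, it sends $\Theta_f$, up to sign, to the class $\Theta_f$ for $\Gamma_3$ and $\cM_{a+n-3,b}$. So the general case follows from the case $n=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:theta}(1) and Proposition \ref{prop:unique}, the class $\Eis_{f,r}$ exists and is unique, and $\Theta_f\sim\Lalg(f,r)\Eis_{f,r}$. By Theorem \ref{thm:theta}(2), we have $K\Theta_f\cap H^{n-1}_{\rm int}=\cO\Theta_f$.
\end{proof}

\section{Applications}

\subsection{Torsion in the cohomology of $\SL_3(\Z)$}
\begin{proof}[Proof of Theorem \ref{thm:torsion}]
We localize all modules at the maximal ideal generated by $\fp$ and the elements $T(\ell)-c_\ell(f)-\ell^{b+1}$ for $\ell\ne p$. Consider the exact sequence
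\[
H^2(Y,\cM^\vee)\longrightarrow H^2(\partial Y,\cM^\vee)\overset{\partial}{\longrightarrow}H^3_c(Y,\cM^\vee),
\]
where $\partial Y$ is the Borel--Serre boundary. As in the proof of Lemma \ref{lem:boundary}, the face of the Borel subgroup and the groups $H^0$ of the Levi factors do not contribute to the middle term. The groups $H^2$ of the Levi factors vanish since $p>3$. Hence $(\res_{b+1},\res_{b+2})$ identifies the middle term with a direct summand of the torsion-free module $H^1(\Gamma_2,\Sym^{w-2}\cO^2)_\fm^{\oplus2}$.

Let $d$ generate $\mathfrak d$. By Theorem \ref{thm:theta}(1), the restriction of $\Theta_f$ to $\partial Y$ is $d\xi$ for an integral eigenclass $\xi$. So $d$ kills $\partial\xi$. Conversely, if $d'$ kills $\partial\xi$, then $d'\xi$ is the restriction of an integral class $\Xi$. The representation $\cM\otimes\C$ is not self-dual, so its inner cohomology vanishes (see \cite[Chapter II, 6.12]{BW00}). Thus restriction to the boundary is injective modulo torsion, and $\Xi=(d'/d)\Theta_f$ in $H^2_{\rm int}$. By Theorem \ref{thm:theta}(2), $d$ divides $d'$. Therefore $\cO\,\partial\xi\cong\cO/\mathfrak d$.

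By Poincar\'e duality and the universal coefficient theorem, the torsion submodule of $H^3_c(Y,\cM^\vee)$ is dual to that of $H^3(\Gamma_3,\cM)$. This gives the last claim.
\end{proof}

\subsection{Surjectivity of the theta lift}
\begin{proof}[Proof of Theorem \ref{thm:surj}]
The lattice $\mathcal S:=S_w(\SL_2(\Z),\cO)_\fm$ is the $\cO$-dual of $\T_\fm$, through the non-constant Fourier coefficients. Hence the $\fm$-component of $\theta(z)$ lies in $\mathcal S$ for every integral $z$. By \eqref{eq:hecke}, the image is stable under the $T_\ell$ with $\ell\ne p$, and these generate $\T_\fm$ by Lemma \ref{lem:katz}.

Since $\T_\fm$ is Gorenstein, $\mathcal S/\fm\mathcal S$ is one-dimensional. We have $\lambda(\fm\mathcal S)\subset\fp$. By Theorem \ref{thm:theta}(2) and \eqref{eq:period}, $\lambda(\theta(z))$ is a unit for some $z$. Hence the image is not contained in $\fm\mathcal S$, and Nakayama's lemma shows that it is all of $\mathcal S$.
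\end{proof}

\end{document}
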